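# Ricci flow smoothing under a Hardy inequality for the curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, for small $\varepsilon$, the Ricci flow propagates the operator inequality $|\mathrm{Rm}|\le-\varepsilon\Delta+\Lambda$. This gives a local existence and smoothing theorem with dimensional constants. It needs no pointwise curvature bound, no volume bound and no noncollapsing. A complete manifold satisfying the inequality with $\Lambda=0$ is diffeomorphic to a complete flat manifold. As a special case, we remove the auxiliary hypotheses from the theorems on small $L^{n/2}$ curvature concentration of Chan–Chen–Lee and later authors. This answers questions of Huang–Peng and Lee–Lee.

## 1. Introduction

### Previous results

Let $n\ge3$. Chan, Chen and Lee [CCL, Theorem 1.2] consider a complete Ricci flow of bounded curvature whose initial metric satisfies, for all $x$,
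$$\mathrm{Ric}\ge-\lambda,\qquad \nu(B(x,5),g_0,1)\ge-A,\qquad \|\mathrm{Rm}\|_{L^{n/2}(B(x,2))}\le\sigma .$$
Here $\nu$ is Wang's local entropy [Wa], and $\sigma$ is small in terms of $n$ and $A$. Up to a time $T(n,A,\lambda)$, and with $C_0=C_0(n,A,\lambda)$, they prove
$$|\mathrm{Rm}|\le C_0\sigma/t,\qquad \mathrm{inj}\ge \sqrt t/C_0,\qquad \|\mathrm{Rm}\|_{L^{n/2}(B_t(x,1))}\le C_0\sigma .$$

Later work keeps small $L^{n/2}$ curvature and a Sobolev or entropy bound, and weakens the other hypotheses.

* Chan–Huang–Lee [CHL] allow unbounded curvature, assuming volume ratio bounds and lower bounds on the scalar and Ricci curvature. Martens [Ma] removed the scalar curvature hypothesis.
* M.-C. Lee and T.-K. Lee [LL] removed all Ricci hypotheses and made the result local. They assume $\mathrm{Vol}\,B(x,s)\le v_0s^n$, and their constants depend on $v_0$ and on the Sobolev constant. When their hypotheses hold at all scales, the manifold is diffeomorphic to $\mathbb R^n$. They ask whether the volume hypothesis is needed for this.
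* Chau–Martens [CM1] obtain an immortal flow when $S\|\mathrm{Rm}\|_{L^{n/2}(M)}$ is below a dimensional constant, where $S$ is the Sobolev constant. They assume bounded curvature. Huang–Peng [HP] show that $M$ is then diffeomorphic to $\mathbb R^n$, and ask whether bounded curvature can be dropped. In [CM2] it is replaced by bi-Lipschitz equivalence to a metric of bounded curvature together with a Morrey condition.

The strongest results of this type known to me are those of [LL] and [CM2]. In a different direction, Chan–Lee [CL] construct flows without noncollapsing under a subcritical averaged curvature condition.

### New results

A *test function* on an open set $U$ is a Lipschitz function with compact support in $U$. We say that $(U,g)$ satisfies $H(\varepsilon,\Lambda)$ if
$$\int|\mathrm{Rm}|\,u^2\,d\mu\le\varepsilon\int|\nabla u|^2\,d\mu+\Lambda\int u^2\,d\mu\qquad\text{for all test functions $u$ on }U .$$
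Put
$$\delta_{U,g}(x)=\sup\{s:B_g(x,s)\Subset U\},\qquad U[s]=\{x\in U:\delta_{U,g}(x)>s\}.$$
For a Ricci flow, $U[s]$ refers to the initial metric.

**Theorem A.** *For each $n\ge2$ there are $\varepsilon_n,T_n,C_n>0$ with the following property. Let $(M^n,g_0)$ be any Riemannian manifold, let $r>0$ and $0<\varepsilon\le\varepsilon_n$, and let $\mathcal U$ be a family of open sets, each satisfying $H(\varepsilon,r^{-2})$. Then there is a smooth Ricci flow on $\bigcup_{U\in\mathcal U}U[r]\times[0,T_nr^2]$ with $g(0)=g_0$ such that*
$$|\mathrm{Rm}|\le C_n\Big(\frac\varepsilon t+\frac1{r^2}\Big),$$
*and each $(U[r],g(t))$ satisfies $H(\varepsilon,2r^{-2})$.*

*If $g_0$ is complete and the sets $U[r]$ cover $M$, the flow is complete. If $g_0$ also has bounded curvature, it is the unique complete flow of bounded curvature starting at $g_0$.*

**Theorem B.** *Let $(M^n,g_0)$, $n\ge2$, be complete and connected, and satisfy $H(\varepsilon,0)$ with $0<\varepsilon\le\varepsilon_n$. Then there is a complete Ricci flow on $M\times[0,\infty)$ starting at $g_0$ that satisfies $|\mathrm{Rm}|\le C_n\varepsilon/t$ and $H(\varepsilon,0)$ at all times. As $t\to\infty$, its Levi-Civita connections converge to the Levi-Civita connection of a complete flat metric on $M$.*

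Thus a manifold carries a complete metric satisfying $H(\varepsilon_n,0)$ if and only if it carries a complete flat metric.

To compare with earlier work, let $n\ge3$ and consider the Sobolev inequality
$$\|u\|_{2n/(n-2)}^2\le S\int\big(|\nabla u|^2+r^{-2}u^2\big)\,d\mu\qquad\text{for all test functions $u$ on }U. \tag{1.1}$$
We use the weak $L^{n/2}$ norm
$$\|F\|_{*,U}=\sup_{E\subset U,\ 0<\mu(E)<\infty}\mu(E)^{\frac2n-1}\int_E|F|\,d\mu\ \le\ \|F\|_{L^{n/2}(U)} .$$

**Theorem C.** *For each $n\ge3$ there is $\sigma_n>0$ such that the following hold for $0<\varepsilon\le\sigma_n$.*

1. *Suppose each $U\in\mathcal U$ satisfies (1.1) and $S\|\mathrm{Rm}\|_{*,U}\le\varepsilon$. Then Theorem A applies with $16\varepsilon$ in place of $\varepsilon$, and $\mathrm{inj}_{g(t)}\ge c(n,S)\sqrt t$ on each $U[3r/2]$.*

2. *Suppose $g_0$ is complete and every ball $U$ of radius $2r$ satisfies (1.1) and $\|\mathrm{Rm}\|_{L^{n/2}(U)}\le\sigma:=\varepsilon/S$. Then, for all $x\in M$, $0<t\le T_nr^2$ and $0<s\le r$, this flow satisfies*
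$$|\mathrm{Rm}|\le \frac{C_nS\sigma}t,\qquad \|\mathrm{Rm}_{g(t)}\|_{L^{n/2}(B_t(x,r))}\le C_n\sigma,\qquad \mathrm{Vol}_{g_0}B_0(x,s)\le C_ns^n .$$

3. *Suppose $(M,g_0)$ is complete and connected, satisfies (1.1) with $U=M$ and $r=\infty$, and has $S\|\mathrm{Rm}\|_{*,M}\le\varepsilon$. Then Theorem B applies with $16\varepsilon$ in place of $\varepsilon$, we have $\mathrm{inj}_{g(t)}\ge c(n,S)\sqrt t$ for all $t>0$, and $M$ is diffeomorphic to $\mathbb R^n$. If $S\|\mathrm{Rm}\|_{L^{n/2}(M)}\le\varepsilon$, the estimates in (2) hold with $r=\infty$.*

Part (3) answers the questions of [HP] and [LL]. The volume hypothesis of [LL] becomes a conclusion, and the weak $L^{n/2}$ norm suffices for the diffeomorphism. The theorem of [CCL] improves as follows.

**Corollary D.** *Let $(M^n,g_0)$, $n\ge3$, be complete. Suppose that for all $x$*
$$\nu(B_0(x,2),g_0,1)\ge-A,\qquad \|\mathrm{Rm}\|_{L^{n/2}(B_0(x,2))}\le\sigma,$$
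*where $0<\sigma\le c_ne^{-2A/n}$. Then there is a complete Ricci flow from $g_0$ on $[0,T_n]$ with*
$$|\mathrm{Rm}|\le C_ne^{2A/n}\sigma/t,\qquad \mathrm{inj}_{g(t)}\ge c(n,A)\sqrt t,\qquad \|\mathrm{Rm}_{g(t)}\|_{L^{n/2}(B_t(x,1))}\le C_n\sigma .$$

Neither bounded curvature nor a Ricci bound is assumed, and the lifespan depends only on $n$. Section 7 shows that Theorems A and B also cover metrics outside the $L^{n/2}$ theory.

The main new ingredient is the comparison principle of Section 3. It takes the place of the entropy monotonicity used in earlier work.

## 2. Preliminaries

Constants $C,c>0$ depend only on $n$ and may change from line to line. A disconnected manifold is called complete if each component is. We write $\Box=\partial_t-\Delta_{g(t)}$, and $B_t,d_t,\mu_t$ for the balls, distance and volume of $g(t)$. For a ball $B$, the concentric ball with $k$ times the radius is $kB$.

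The function $\delta_{U,g}$ depends only on $g|_U$ and is monotone in $U$. On each component it is $1$-Lipschitz or identically infinite. It satisfies $\delta_{U[s],g}\ge\delta_{U,g}-s$ on $U[s]$. If $U$ lies in a complete manifold, $\delta_{U,g}$ is the distance to the complement of $U$.

The inequality $\Box|\mathrm{Rm}|^2\le-2|\nabla \mathrm{Rm}|^2+C|\mathrm{Rm}|^3$ gives, for $\eta>0$,
$$\Box\rho\le C|\mathrm{Rm}|^2,\qquad\text{where }\rho=(|\mathrm{Rm}|^2+\eta^2)^{1/2}. \tag{2.1}$$

We use four standard facts.

**(F1) Existence** [Shi]. A complete metric with $|\mathrm{Rm}|\le K$ starts a complete Ricci flow on $[0,c/K]$ with $|\mathrm{Rm}|\le2K$. Any complete flow with $|\mathrm{Rm}|\le K$ satisfies $|\nabla^k\mathrm{Rm}|\le C(n,k)Kt^{-k/2}$ for $0<t\le1/K$. Complete flows of bounded curvature are determined by their initial data [CZ].

**(F2) Shrinking balls** [ST1, Corollary 3.3]. There is $\beta=\beta(n)$ such that, if $|\mathrm{Rm}|\le2/t$ and $B_0(x,s)$ is relatively compact in the domain of the flow, then $B_t(x,s-\beta\sqrt t)\subset B_0(x,s)$. In particular, such a flow is complete if its initial metric is.

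**(F3) Compactness** ([Ch]; see [ST2, Section 4]). Suppose $|\mathrm{Rm}|\le2/t$, the ball $B_0(x,2s)$ is relatively compact in the domain, and $|\mathrm{Rm}_{g(0)}|\le s^{-2}$ on it. Then $|\mathrm{Rm}|(x,t)\le Cs^{-2}$. Together with Shi's local estimates up to the initial time, this has the following consequence. A sequence of flows on $W_j\times[0,T]$, with open sets $W_j$ increasing to $W$, with the same smooth initial metric and with $|\mathrm{Rm}|\le2/t$, subconverges in $C^\infty_{\rm loc}(W\times[0,T])$.

**(F4) Mean value inequality.** Suppose $B=B_t(x,\sqrt t)$ is relatively compact in the domain and $|\mathrm{Rm}|\le4/t$ on $B\times[t/2,t]$. Then
$$|\mathrm{Rm}|(x,t)\le\frac C{t\,\mu_t(B)}\int_{t/2}^t\int_{\frac12B}|\mathrm{Rm}|\,d\mu_s\,ds .$$
This is Moser iteration for (2.1), using the volume-normalized local Sobolev inequality [SC]. It needs no lower volume bound.

In the setting of (F4), suppose also that $(B,g(s))$ satisfies $H(\varepsilon,\Lambda)$ for $s\in[t/2,t]$. Testing with a cutoff equal to $1$ on $\frac12B$ gives
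$$|\mathrm{Rm}|(x,t)\le C(\varepsilon/t+\Lambda). \tag{2.2}$$

The next two lemmas are known; the second is Hochard's conformal completion [Ho]. We include proofs to make clear that no injectivity radius bound is needed.

**Lemma 2.1.** *Let $(W,g)$ have $|\mathrm{Rm}|\le1$, and let $d$ be a $1$-Lipschitz function on $W$. There is a smooth function $\psi$ on $W[1]$ with $|\psi-d|\le1$ and $|\nabla\psi|+|\nabla^2\psi|\le C$.*

*Proof.* Fix $0\le\chi\in C_c^\infty((-\frac14,\frac14))$ with $\chi(0)>0$. Set
$$k(x,y)=\sum_{|v|<1,\ \exp_xv=y}\chi(|v|^2),\qquad \psi(x)=\frac{\int k(x,y)\,d(y)\,d\mu(y)}{\int k(x,y)\,d\mu(y)} .$$
Geodesics of length less than $1$ have no conjugate points. So each summand is $\chi$ of a smooth local branch of the squared distance from $y$. By Hessian comparison, its first two derivatives in $x$ are bounded by $C$. The area formula for $\exp_x$ gives
$$\int k\,d\mu(y)\ge c,\qquad \int\big(k+|\nabla_xk|+|\nabla_x^2k|\big)\,d\mu(y)\le C .$$
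The estimates at a point $x_0$ follow after subtracting the constant $d(x_0)$ from $d$. ∎

If $g$ starts a complete flow on $[0,1]$ with $|\mathrm{Rm}|\le1$, the derivative bounds for $\psi$ hold with respect to every $g(t)$. Indeed, the metrics are uniformly equivalent, and by (F1) the time derivative of the connection is at most $Ct^{-1/2}$.

**Lemma 2.2.** *Let $(W,g)$ have $|\mathrm{Rm}|\le1$. There are an open set $N$ with $W[5]\subset N\subset W$ and a complete metric $h$ on $N$ such that $h=g$ on $W[5]$ and $|\mathrm{Rm}_h|\le C$.*

*Proof.* Apply Lemma 2.1 to $\min(\delta_{W,g},6)$ and put $N=\{x\in W[1]:\psi(x)>3\}$. Fix a smooth $\theta:(3,\infty)\to(0,1]$ with $\theta(s)=s-3$ near $3$ and $\theta=1$ on $[4,\infty)$. Let $\omega=\theta\circ\psi$ and $h=\omega^{-2}g$. Then $h=g$ on $W[5]$, and
$$|\mathrm{Rm}_h|_h\le C\big(\omega^2|\mathrm{Rm}_g|+\omega|\nabla^2\omega|+|\nabla\omega|^2\big)\le C .$$
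A path of finite $h$-length has finite $g$-length and stays in $W[2]$, so it has a limit in $W[1]$. Since $\log\omega$ is $h$-Lipschitz, this limit lies in $N$. Hence $h$ is complete. ∎

## 3. A comparison principle

Let $f$ solve $\Box f=0$ along a Ricci flow. Then
$$\Box\Delta f=2\langle \mathrm{Ric},\nabla^2f\rangle,\qquad \Box|\nabla f|^2=-2|\nabla^2f|^2 .$$
In the spirit of Li–Yau [LY], consider
$$Q=\Delta f+\varepsilon^{-1}|\nabla f|^2+\rho .$$
By (2.1) and Cauchy–Schwarz, there is $b=b(n)\ge1$ with
$$\Box Q\le-(2\varepsilon^{-1}-1)|\nabla^2f|^2+b|\mathrm{Rm}|^2 .$$

The key observation is that $|\mathrm{Rm}|\le Q-\Delta f\le Q+\sqrt n\,|\nabla^2f|$. So the Hessian term absorbs the part of the curvature that exceeds $Q$. If $|\mathrm{Rm}|\le1$, then
$$|\mathrm{Rm}|^2\le2\min(1,Q_+)^2+2n|\nabla^2f|^2 .$$
Put $\varepsilon_*=1/(1+nb)$ and $\Phi(s)=2b\min(1,s_+)^2$. For $\varepsilon\le\varepsilon_*$ and $|\mathrm{Rm}|\le1$ we obtain
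$$\Box Q\le\Phi(Q)-|\nabla^2f|^2 . \tag{3.1}$$
The function $\Phi$ is bounded, nondecreasing and $4b$-Lipschitz.

**Proposition 3.1.** *Let $(N,g(t))$, $t\in[0,1]$, be a complete Ricci flow with $|\mathrm{Rm}|\le1$. Let $0<\varepsilon\le\varepsilon_*$, and let $V$ be a bounded smooth function with $\Box V\ge\Phi(V)$. If*
$$\int|\mathrm{Rm}|\,u^2\,d\mu_t\le\int\big(\varepsilon|\nabla u|^2+Vu^2\big)\,d\mu_t\qquad\text{for all test functions }u \tag{3.2}$$
*holds at $t=0$, then it holds for all $t\in[0,1]$.*

*Proof.* We may assume $N$ is connected. Fix $\eta>0$. In this proof, constants $C'$ may depend on all the data. They do not enter the conclusion.

Fix $o\in N$, and let $\psi_0\ge1$ be the smoothing of $d_0(o,\cdot)+2$ from Lemma 2.1. Composing a fixed cutoff with $\psi_0/j$ gives functions $0\le\chi_j\le1$ that equal $1$ on $\{\psi_0\le j\}$ and are supported in $\{\psi_0\le2j\}$. They satisfy $|\nabla\chi_j|+|\nabla^2\chi_j|\le C/j$ at all times. The proper strict supersolution $\psi_0+Ct$ justifies the maximum principle for subsolutions that are bounded above.

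*Step 1: the initial function.* At $t=0$, the operator $P=-\varepsilon\Delta+V+\eta-\rho$ is nonnegative. Hence there are a smooth $w>0$ and a constant $\kappa\ge0$ with $Pw=\kappa w$. For compact $N$, take the first eigenfunction. For noncompact $N$, this holds with $\kappa=0$ by [FS, Theorem 1].

Since $\Delta w/w$ and the curvature are bounded, $|\nabla\log w|$ is bounded. To see this, lift $w$ by the exponential map to tangent balls of a fixed radius. Then apply the Harnack inequality and interior $W^{2,q}$ estimates, $q>n$, in harmonic coordinates.

Thus $f_0=\varepsilon\log w$ is smooth and Lipschitz, and at $t=0$
$$\Delta f_0+\varepsilon^{-1}|\nabla f_0|^2+\rho=\varepsilon\frac{\Delta w}w+\rho\le V+\eta . \tag{3.3}$$

*Step 2: the heat flow.* Let $f_j$ be the bounded solution of $\Box f_j=0$ with initial value $\chi_jf_0$. These initial values have uniformly bounded gradients, because $f_0$ grows at most linearly. Each $|\nabla f_j|$ is bounded, by the local Bernstein estimate. Since $\Box|\nabla f_j|^2\le0$, the maximum principle gives $|\nabla f_j|\le C'$ and $|f_j|\le C'(\psi_0+Ct)$, uniformly in $j$.

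By local parabolic estimates, a subsequence converges to a smooth solution $f$ on $N\times[0,1]$ with $f(\cdot,0)=f_0$ and $|\nabla f|\le C'$. Define $Q$ using this $f$.

*Step 3: $Q$ is bounded above.* Since $Q-\Delta f$ is bounded, (3.1) gives $\Box Q\le C'-Q^2/(2n)$. At a positive maximum of $\chi_j^2Q$ with $t>0$, we have $\chi_j\nabla Q=-2Q\nabla\chi_j$, and so
$$0\le\Box(\chi_j^2Q)\le\chi_j^2\Big(C'-\frac{Q^2}{2n}\Big)+CQ .$$
Multiplying by $\chi_j^2$ bounds $\chi_j^2Q$ at that point, independently of $j$. At $t=0$ we have (3.3). Hence $\sup Q<\infty$.

*Step 4: comparison.* Where $Q>V$, we have $\Box(Q-V)\le\Phi(Q)-\Phi(V)\le4b(Q-V)$. By (3.3) and the maximum principle, $Q\le V+\eta e^{4bt}$. For a test function $u$, integration by parts gives
$$\int\rho u^2=\int Qu^2+\int\big(2u\langle\nabla u,\nabla f\rangle-\varepsilon^{-1}|\nabla f|^2u^2\big)\le\int(V+\eta e^{4b})u^2+\varepsilon\int|\nabla u|^2 .$$
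Let $\eta\to0$. ∎

## 4. Proof of Theorem A

We extend the flow repeatedly on shrinking domains, following Hochard [Ho] and Simon–Topping [ST2]. Cheng [Che] and Lee–Lee [LL] carry an entropy bound through such an induction. We carry the condition $H$ instead.

**Lemma 4.1.** *There are dimensional constants $a\in(0,1]$ and $L,C_1\ge1$ with the following property. If $(W,g)$ has $|\mathrm{Rm}|\le a$, there is a Ricci flow $g(t)$ on $W[L]\times[0,1]$ with $g(0)=g$ and $|\mathrm{Rm}|\le1$ for which the following holds.*

*Let $U\subset W$ be open and satisfy $H(\varepsilon,\lambda)$ for $g$, with $0<\varepsilon\le\varepsilon_*$ and $0\le\lambda\le1/(8b)$. For $D\ge L$, put*
$$U'=U[2D],\qquad\lambda'=\lambda+C_1(\lambda^2+e^{-D}).$$
*Then, for $t\in[0,1]$:*

1. *$(U',g(t))$ satisfies $H(\varepsilon,\lambda')$;*
2. *$|\mathrm{Rm}|(\cdot,1)\le C_1(\varepsilon+\lambda')$ on $U'$;*
3. *$\delta_{U',g(t)}\ge\delta_{U,g}-3D$ on $U'$.*

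*Proof.* Lemma 2.2, rescaled, gives a complete $(N,h)$ with $|\mathrm{Rm}_h|\le Ca$ and $h=g$ on $W[5a^{-1/2}]$. Fix $a$ so small that (F1) gives a complete flow $h(t)$ on $N\times[0,1]$ with $|\mathrm{Rm}|\le1$. Put $L=5a^{-1/2}+\beta+1$, and let $g(t)$ be the restriction of $h(t)$ to $W[L]$. This flow does not depend on $U$.

On $N$ define
$$d=\min\{\mathrm{dist}_h(\cdot,N\setminus U[L]),\,D\},\qquad \theta=\tfrac\pi2\min\{(d-1)_+,1\}.$$
Then $d=D$ on $U'$. If $u$ is a test function on $N$, then $u\sin\theta$ is a test function on $U[L]$, where $h=g$. Also
$$|\nabla(u\sin\theta)|^2\le|\nabla u|^2+u^2|\nabla\theta|^2 .$$
Apply $H(\varepsilon,\lambda)$ to $u\sin\theta$, and use $|\mathrm{Rm}_h|\le1$ for $u\cos\theta$. Adding the two estimates gives, for the metric $h$,
$$\int_N|\mathrm{Rm}|u^2\le\varepsilon\int_N|\nabla u|^2+\lambda\int_Nu^2+4\int_{\{d\le2\}}u^2 . \tag{4.1}$$

Let $\psi$ be the smoothing of $d$ from Lemma 2.1, and set
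$$V=\lambda+8b\lambda^2t+Z,\qquad Z=4e^{3+C_0t-\psi}.$$
For a large dimensional $C_0$ we have $\Box Z=(C_0+\Delta\psi-|\nabla\psi|^2)Z\ge4bZ$. Since $\lambda+8b\lambda^2t\le2\lambda$,
$$\Phi(V)\le\Phi(2\lambda)+4bZ\le8b\lambda^2+4bZ\le\Box V .$$
Moreover $Z\ge4$ on $\{d\le2\}$, so (4.1) gives (3.2) at $t=0$. By Proposition 3.1, (3.2) holds for every $h(t)$.

On the set $G=\{d>D-\beta-1\}$ we have $Z\le Ce^{-D}$. So $(G,h(t))$ satisfies $H(\varepsilon,\lambda')$ if $C_1$ is large. Since $U'\subset G$, this proves (1).

For $x\in U'$, (F2) gives $B_{h(1)}(x,1)\subset B_h(x,1+\beta)\subset G$. Hence (2) follows from (2.2), after increasing $C_1$.

Finally, on $U'$, (F2) gives
$$\delta_{U',g(t)}=\mathrm{dist}_{h(t)}(\cdot,N\setminus U')\ge\delta_{U',g}-\beta\ge\delta_{U,g}-2D-\beta .$$
This proves (3). ∎

*Proof of Theorem A.* By scaling, take $r=1$. Put $C_2=C_1(4+8!)$. Choose $\varepsilon_n\le\varepsilon_*$ and $T=T_n$ so that
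$$2C_2T\le1,\qquad 16bT\le1,\qquad T^{-1/4}\ge\max(L,40),\qquad C_1(\varepsilon_n+2T)\le a/2 .$$

First suppose that $|\mathrm{Rm}_{g_0}|$ is bounded on $W_0=\bigcup_{U\in\mathcal U}U$. Choose $m\in\mathbb N$ so large that $\tau_0=2^{-m}T$ satisfies $|\mathrm{Rm}_{g_0}|\le a/\tau_0$ there. Put
$$\tau_k=2^k\tau_0,\qquad t_0=0,\qquad t_{k+1}=t_k+\tau_k .$$
Then $t_{k+1}<2\tau_k$ and $T\le t_{m+1}<2T$.

For $0\le k\le m+1$ we construct open sets $U_k\subset U$, starting from $U_0=U$, and a flow from $g_0$ on $W_k\times[0,t_k]$, where $W_k=\bigcup_U U_k$. They will satisfy:

* $|\mathrm{Rm}|\le2/t$ for $0<t\le t_k$, and $|\mathrm{Rm}|(\cdot,t_k)\le a/\tau_k$;
* each $(U_k,g(t))$, $0\le t\le t_k$, satisfies $H(\varepsilon,1+C_2t_k)$.

These conditions hold for $k=0$. Suppose they hold for some $k\le m$. Apply Lemma 4.1 to $(W_k,\tau_k^{-1}g(t_k))$ and to each $U_k$, with
$$\lambda=(1+C_2t_k)\tau_k\le2\tau_k,\qquad D=\tau_k^{-1/4}.$$
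After scaling back, this extends the flow to time $t_{k+1}$ on the union $W_{k+1}$ of the sets
$$U_{k+1}=\{x\in U_k:\delta_{U_k,g(t_k)}(x)>2\tau_k^{1/4}\}.$$
The extension is smooth across $t_k$, because the equation determines all time derivatives from $g(t_k)$. On the new interval, $|\mathrm{Rm}|\le1/\tau_k\le2/t$.

Since $e^{-D}\le8!\,D^{-8}=8!\,\tau_k^2$, we have $\lambda'/\tau_k\le1+C_2t_{k+1}\le2$. So part (1) of the lemma gives the required condition $H$. Part (2) gives
$$|\mathrm{Rm}|(\cdot,t_{k+1})\le C_1(\varepsilon+2\tau_k)/\tau_k\le a/\tau_{k+1}.$$
This completes the induction.

Now let $x\in U[1]$. We have $3\sum_{k\le m}\tau_k^{1/4}\le20T^{1/4}\le\frac12$. By part (3) of the lemma and induction on $k$, we get $x\in U_{k+1}$ and
$$\delta_{U_{k+1},g(t)}(x)>1-3\sum_{j\le k}\tau_j^{1/4}\ge\tfrac12\qquad\text{for }t\in[t_k,t_{k+1}] .$$
For such $t>0$, therefore, $B_t(x,\sqrt t)\Subset U_{k+1}$, and (2.2) gives $|\mathrm{Rm}|(x,t)\le C(\varepsilon/t+1)$. Since $U[1]\subset U_{m+1}$, the condition $H(\varepsilon,2)$ holds on $U[1]$ at all times.

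In general, exhaust $M$ by increasing open sets $\Omega_j\Subset M$, and apply the above to the families $\{U\cap\Omega_j\}$. The sets $(U\cap\Omega_j)[1]$ increase to $U[1]$. By (F3) the flows subconverge, and both estimates pass to the limit.

The completeness statement follows from (F2). If $g_0$ is complete with bounded curvature, the flow has bounded curvature by (F3), and it is unique by (F1). ∎

From now on we decrease $\varepsilon_n$ and $T_n$ so that $(\beta+4)\sqrt{T_n}\le\frac12$ and so that the estimate of Theorem A implies
$$|\mathrm{Rm}|\le\frac\alpha{n^2t},\qquad\alpha:=\frac1{100}. \tag{4.2}$$
The eigenvalues of $\mathrm{Ric}$ are at most $n|\mathrm{Rm}|$ in absolute value, and the scalar curvature satisfies $|R|\le n^2|\mathrm{Rm}|$. So (4.2) gives, for $0<s\le t$,
$$(s/t)^\alpha g(s)\le g(t)\le(t/s)^\alpha g(s),\qquad (s/t)^\alpha d\mu_s\le d\mu_t\le(t/s)^\alpha d\mu_s . \tag{4.3}$$

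## 5. Proof of Theorem B

Apply Theorem A with $\mathcal U=\{M\}$ and let $r\to\infty$. By (F3), a diagonal argument and (F2), we obtain a complete immortal flow satisfying $|\mathrm{Rm}|\le C_n\varepsilon/t$, the condition $H(\varepsilon,0)$, and (4.2). The next proposition finishes the proof.

**Proposition 5.1.** *Let $g(t)$, $t>0$, be a complete Ricci flow on a connected manifold $M$ satisfying (4.2). As $t\to\infty$, its Levi-Civita connections $\nabla^t$ converge in $C^\infty_{\rm loc}$ to the Levi-Civita connection of a complete flat metric.*

*Proof.* Take $t\ge1$, and write $|\cdot|_t$ for norms with respect to $g(t)$.

*Convergence.* The tensor $\partial_t\nabla^t$ is a linear expression in $\nabla \mathrm{Ric}$. By (F1) on $[t/2,t]$,
$$|(\nabla^t)^k\partial_t\nabla^t|_t\le C_kt^{-(k+3)/2}.$$
This tensor has $k+3$ indices, so (4.3) gives
$$|(\nabla^t)^k\partial_t\nabla^t|_1\le C_kt^{(k+3)(\alpha-1/2)}\le C_kt^{-5/4}.$$
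Let $\Gamma=\nabla^t-\nabla^1$. Then $(\nabla^1)^k\partial_t\Gamma$ is a sum of contractions of the tensors $(\nabla^t)^j\partial_t\nabla^t$, $j\le k$, with products of the tensors $(\nabla^1)^i\Gamma$, $i<k$. By induction on $k$, its $g(1)$-norm is $O(t^{-5/4})$, which is integrable.

Hence $\nabla^t$ converges smoothly to a torsion-free connection $\nabla^\infty$, and
$$|\nabla^\infty-\nabla^t|_t\le C\int_t^\infty(s/t)^{3\alpha}s^{-3/2}\,ds\le Ct^{-1/2}. \tag{5.1}$$
The curvature of $\nabla^t$ has $g(1)$-norm at most $t^{4\alpha-1}$. So $\nabla^\infty$ is flat.

*Completeness.* Let $\gamma$ be a nonconstant $\nabla^\infty$-geodesic, and let $v=|\gamma'|_t$. By (5.1), $|v'|\le Ct^{-1/2}v^2$. Also $v(0)\le t^\alpha|\gamma'(0)|_1$. Hence $v\le2v(0)$ for parameter values up to $ct^{1/2-\alpha}/|\gamma'(0)|_1$. Since $g(t)$ is complete, $\gamma$ exists on that whole interval. Letting $t\to\infty$ shows that $\nabla^\infty$ is geodesically complete.

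*A parallel metric.* Fix $o\in M$. Let $E$ be the space of symmetric bilinear forms on $T_oM$ that are invariant under the holonomy group of $\nabla^\infty$. By finite dimensionality, there are finitely many piecewise smooth loops $\gamma_1,\dots,\gamma_m$ at $o$, with holonomies $P_i$, such that $E$ is the kernel of the linear map
$$\mathcal L(q)=(P_i^*q-q)_{i=1}^m .$$
Below, $C'$ may depend on these loops but not on $t$.

Each $\gamma_i$ has $g(t)$-length at most $C't^\alpha$. By (5.1), $\nabla^\infty$-parallel transport around $\gamma_i$ changes the logarithm of the $g(t)$-length of a vector by at most $C't^{\alpha-1/2}$. With (4.3), this gives
$$|\mathcal L(g_o(t))|_1\le C't^{2\alpha-1/2}.$$
Since $\mathcal L$ is a fixed linear map, there is $q_t\in E$ with $|q_t-g_o(t)|_1\le C't^{2\alpha-1/2}$. On the other hand, $g_o(t)\ge t^{-\alpha}g_o(1)$. Since $3\alpha<\frac12$, the form $q_t$ is positive definite for large $t$.

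Parallel transport extends one such $q_t$ to a Riemannian metric $\bar g$ with $\nabla^\infty\bar g=0$. Its Levi-Civita connection is $\nabla^\infty$, so $\bar g$ is flat and complete. ∎

## 6. Small curvature concentration

### 6.1 From Sobolev and entropy bounds to $H$

The bound $\nu(U,g,1)\ge-A$ means that
$$\int u^2\log u^2\le\tau\int(4|\nabla u|^2+Ru^2)-\frac n2\log(4\pi\tau)-n+A \tag{6.1}$$
for all $0<\tau\le1$ and all test functions $u\ge0$ on $U$ with $\int u^2=1$.

**Lemma 6.1.** *Let $n\ge3$.*

(a) *If $U$ satisfies (1.1) and $S\|\mathrm{Rm}\|_{*,U}\le\varepsilon$, then it satisfies $H(16\varepsilon,16\varepsilon r^{-2})$.*

(b) *If $\nu(U,g,1)\ge-A$ and $512n^2e^{2A/n}\|\mathrm{Rm}\|_{*,U}\le1$, then (1.1) holds with $r=1$ and $S=2048e^{2A/n}$.*

*Proof.* We use the truncation method (see [BCLS]). For a test function $u$ and $k\in\mathbb Z$, put
$$u_k=\min\{(|u|-2^k)_+,2^k\},\qquad m_k=\mu\{|u|>2^k\}.$$
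Let $\vartheta=1-\frac2n$ and $X=\sum_k4^km_k^\vartheta$, which is finite. We have $\sum u_k^2\le u^2$ and $\sum|\nabla u_k|^2\le|\nabla u|^2$ almost everywhere. Since $u^2\le4\sum4^k\mathbf 1_{\{|u|>2^k\}}$,
$$\|u\|_{2n/(n-2)}^2\le4X,\qquad\int|\mathrm{Rm}|u^2\le4\|\mathrm{Rm}\|_{*,U}X . \tag{6.2}$$

(a) Applying (1.1) to $u_k$ gives $4^km_{k+1}^\vartheta\le S\int(|\nabla u_k|^2+r^{-2}u_k^2)$. Summing gives $X\le4S\int(|\nabla u|^2+r^{-2}u^2)$. Now use (6.2).

(b) Let $\mathcal E(u)=\int\big(4|\nabla u|^2+(|R|+1)u^2\big)$. In (6.1) take $\tau=1/\mathcal E(u)\le1$. Jensen's inequality gives $\int u^2\log u^2\ge-\log\mu\{u>0\}$. By homogeneity, every test function $u\ge0$ therefore satisfies
$$\int u^2\le e^{2A/n}\mu\{u>0\}^{2/n}\mathcal E(u).$$
For $u_k$, this gives $4^km_{k+1}\le e^{2A/n}m_k^{2/n}\mathcal E(u_k)$, and so
$$4^km_{k+1}^\vartheta\le\big(e^{2A/n}\mathcal E(u_k)\big)^\vartheta\big(4^km_k^\vartheta\big)^{1-\vartheta}.$$
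Summing and using Hölder's inequality gives $X/4\le(e^{2A/n}\mathcal E(u))^\vartheta X^{1-\vartheta}$. Since $\vartheta\ge\frac13$, we get from (6.2) that
$$X\le64e^{2A/n}\mathcal E(u)\le256e^{2A/n}\Big(\int(|\nabla u|^2+u^2)+n^2\|\mathrm{Rm}\|_{*,U}X\Big).$$
Absorb the last term and use (6.2) again. ∎

By (b), Corollary D follows from Theorem C(1) and (2). By (a), Theorems A and B apply as claimed in Theorem C once $16\sigma_n\le\varepsilon_n$.

In §§6.2–6.4 we scale so that $r=1$ and write $T=T_n$. The only properties of the flow that we use are the conclusions of Theorem A and their consequences (4.2) and (4.3).

### 6.2 Noncollapsing: proof of Theorem C(1)

Let $x\in U[3/2]$ and $0<t\le T$. Put $B=B_t(x,\sqrt t)$ and $v=\mu_t(B)$. By (F2), $4B\subset B_0(x,\frac12)\Subset U[1]$. By Bishop–Gromov,
$$\mu_t(2B)\le Cv,\qquad \mu_t(\tfrac12B)\ge cv,\qquad v\le Ct^{n/2}.$$

For $0<s\le t$, test $H(16\varepsilon,2)$ at time $s$ with the function $\min\{1,(2-d_t(x,\cdot)/\sqrt t)_+\}$. Using (4.3), we get
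$$\int_B|\mathrm{Rm}|(\cdot,s)\,d\mu_t\le Ct^{-1}(t/s)^{3\alpha}v .$$
Define
$$F_s=\exp\Big(2n^2\int_s^t|\mathrm{Rm}|(\cdot,s')\,ds'\Big).$$
By (4.2), $F_s\le(t/s)^{2\alpha}$. Also $F_0=1+2n^2\int_0^t|\mathrm{Rm}|(\cdot,s)F_s\,ds$. Since $5\alpha<1$, it follows that
$$\int_BF_0\,d\mu_t\le Cv . \tag{6.3}$$

At each point, $g_0$ and $g(t)$ agree up to a factor of at most $F_0^{1/2}$, and so do their volume forms. In particular,
$$\mu_0\big(B_t(x,\sqrt t)\big)\le Ct^{n/2}. \tag{6.4}$$
By Cauchy–Schwarz, $\mu_t(\frac12B)^2\le\mu_0(\frac12B)\int_BF_0\,d\mu_t$. Hence $\mu_0(\frac12B)\ge cv$.

Now apply (1.1), for $g_0$, to $\phi=(1-d_t(x,\cdot)/\sqrt t)_+$. With (6.3),
$$cv^{1-2/n}\le S\int\big(|\nabla\phi|_{g_0}^2+\phi^2\big)\,d\mu_0\le\frac{2S}t\int_BF_0\,d\mu_t\le\frac{CSv}t .$$
Therefore
$$\mu_t\big(B_t(x,\sqrt t)\big)\ge c\,(t/S)^{n/2}. \tag{6.5}$$
By Cheeger–Gromov–Taylor [CGT], the curvature bound (4.2) and the volume bound (6.5) imply $\mathrm{inj}_{g(t)}(x)\ge c(n,S)\sqrt t$. ∎

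### 6.3 Curvature estimates in Theorem C(2)

Put $p=n/2>1$ and $B^x=B_T(x,\sqrt T)$. For every $x$, the ball $4B^x$ lies in $B_0(x,\frac12)$ and satisfies $H(16\varepsilon,2)$ at all times.

Let $\zeta$ be a time-independent test function on $4B^x$. As in [CCL, Lemma 2.1], (2.1) and integration by parts give
$$\frac d{dt}\int\zeta^2\rho^p\le-c\int|\nabla(\zeta\rho^{p/2})|^2+C\int|\nabla\zeta|^2\rho^p+C\int|\mathrm{Rm}|\,\zeta^2\rho^p .$$
Apply $H(16\varepsilon,2)$ to $\zeta\rho^{p/2}$. If $\sigma_n$ is small, the right side is at most $C\int(|\nabla\zeta|^2+\zeta^2)\rho^p$.

Take $\zeta=\phi_x^k$, where
$$\phi_x=\min\{1,(2-d_T(x,\cdot)/\sqrt T)_+\},\qquad k=4(p+1).$$
By (4.3), $|\nabla\phi_x|^2_{g(s)}\le Cs^{-\alpha}$. Let $E_x(t)=\int\phi_x^{2k}|\mathrm{Rm}|^p\,d\mu_t$. Integrating in time and letting $\eta\to0$ gives
$$E_x(t)\le\sigma^p+C\int_0^ts^{-\alpha}\Big(\int\phi_x^{2k-2}|\mathrm{Rm}|^p\,d\mu_s\Big)ds . \tag{6.6}$$

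We use (6.6) twice. First, (4.2) and (4.3) give $\int_{2B^x}|\mathrm{Rm}|^p\,d\mu_s\le Cs^{-p-1}$. By Hölder's inequality, the inner integral in (6.6) is at most
$$E_x(s)^{1-1/k}(Cs^{-p-1})^{1/k}\le Cs^{-1/4}(1+E_x(s)).$$
By Gronwall's lemma, $E(t)=\sup_xE_x(t)$ is bounded on $[0,T]$.

Second, Bishop–Gromov for $g(T)$ shows that $2B^x$ is covered by at most $C$ balls $B^y$. So the inner integral is also at most $CE(s)$. Taking the supremum over $x$ and applying Gronwall's lemma again gives $E\le C\sigma^p$. Covering once more,
$$\int_{4B^x}|\mathrm{Rm}|^p\,d\mu_t\le C\sigma^p\qquad\text{for all }x\in M,\ 0\le t\le T. \tag{6.7}$$

By (F4), Hölder's inequality and (6.5),
$$|\mathrm{Rm}|(z,t)\le\frac{CS}t\Big(\frac1t\int_{t/2}^t\int_{B_t(z,\sqrt t)}|\mathrm{Rm}|^p\,d\mu_s\,ds\Big)^{1/p}. \tag{6.8}$$
By (4.3), $B_t(z,j\sqrt t)\subset jB^z$ for all $j>0$. So (6.7) and (6.8) give $|\mathrm{Rm}|\le CS\sigma/t$.

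### 6.4 Distances and volumes in Theorem C(2)

We claim that
$$B_t(x,\tfrac12\sqrt\tau)\subset B_\tau(x,\sqrt\tau)\qquad\text{for }0<\tau\le T,\ 0\le t\le\tau. \tag{6.9}$$
Define
$$\ell(t)=\min\big\{\sqrt\tau,\ \mathrm{dist}_{g(t)}\big(x,M\setminus B_\tau(x,\sqrt\tau)\big)\big\}.$$
This function is Lipschitz on $[0,\tau]$, since it depends only on the metric on a fixed compact set. Also $\ell(\tau)=\sqrt\tau$.

Let $t\in(0,\tau)$ be a point of differentiability. If $\ell(t)=\sqrt\tau$, then $\ell'(t)=0$. Otherwise $\ell(t)$ is the length of a minimizing $g(t)$-geodesic $\gamma$ in the closure of $B_\tau(x,\sqrt\tau)\subset B^x$, and
$$\ell'(t)\le n\int_\gamma|\mathrm{Rm}| .$$

Divide $\gamma$ into $J\le2\sqrt{\tau/t}$ arcs of length $\sqrt t$, the last possibly shorter, with initial points $z_i$. The balls $B_t(z_i,2\sqrt t)$ lie in $4B^x$. Because $\gamma$ minimizes, each point lies in at most five of them. By (6.7), the numbers
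$$e_i=\frac1t\int_{t/2}^t\int_{B_t(z_i,2\sqrt t)}|\mathrm{Rm}|^p\,d\mu_s\,ds$$
satisfy $\sum e_i\le C\sigma^p$. Applying (6.8) on each arc and then Hölder's inequality,
$$\ell'(t)\le CSt^{-1/2}\sum_ie_i^{1/p}\le CS\sigma\,t^{-1/2}J^{1-2/n}\le C\varepsilon\,\tau^{\frac12-\frac1n}\,t^{\frac1n-1}.$$
This is integrable at $t=0$. Hence $\ell\ge(1-C\varepsilon)\sqrt\tau$ on $[0,\tau]$, which proves (6.9) if $\sigma_n$ is small.

Apply (6.9) with $\tau=T$ successively along a $g(t)$-geodesic. This gives $B_t(x,1)\subset B_T(x,C)$, so $B_t(x,1)$ is covered by at most $C$ balls $B^y$. Then (6.7) gives
$$\|\mathrm{Rm}_{g(t)}\|_{L^{n/2}(B_t(x,1))}\le C\sigma .$$

For $s\le\frac12\sqrt T$, use (6.9) with $t=0$ and $\tau=4s^2$, together with (6.4). This gives $\mu_0(B_0(x,s))\le Cs^n$. For $\frac12\sqrt T\le s\le1$, the same bound follows from (6.4) and the covering of $B_0(x,1)$. This proves Theorem C(2). ∎

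### 6.5 Proof of Theorem C(3)

By Lemma 6.1(a), $g_0$ satisfies $H(16\varepsilon,0)$. The flow of Theorem B satisfies the conclusions of Theorem A for every $r$. So §6.2 applies at every scale, and so do §§6.3–6.4 under the $L^{n/2}$ hypothesis. Letting $r\to\infty$ gives the stated estimates.

By (4.3), a fixed smooth loop has $g(t)$-length $O(t^\alpha)$, whereas $\mathrm{inj}_{g(t)}\ge c(n,S)\sqrt t$. Hence every loop is contractible. By Theorem B, the simply connected manifold $M$ carries a complete flat metric, so it is diffeomorphic to $\mathbb R^n$. ∎

## 7. Examples

**Infinite $L^{n/2}$ curvature.** Let $n\ge3$ and let $\kappa>0$ be small. On $\mathbb R^n$ take
$$g=ds^2+s^2\Big(1-\frac{\kappa s^2}{1+s^2}\Big)^2g_{S^{n-1}} .$$
This metric is $2$-bi-Lipschitz to the Euclidean one, so (1.1) holds with $r=\infty$ and $S=S(n)$. Its curvature satisfies $|\mathrm{Rm}|\le C\kappa/(1+s^2)$ and is comparable to $\kappa s^{-2}$ at infinity. Thus $\|\mathrm{Rm}\|_{*,\mathbb R^n}\le C\kappa$ and Theorem C(3) applies, although $\|\mathrm{Rm}\|_{L^{n/2}}=\infty$.

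**No Ricci bound and no volume bounds.** Let $n\ge4$ and $\eta>0$. On $\mathbb R^{n-1}\times\mathbb R$ take
$$g_\eta=dy^2+(|y|^2+\eta^2)^\kappa dz^2 .$$
Similar degenerations appear in [LNN]. The warped product formulas give $|\mathrm{Rm}|\le C\kappa|y|^{-2}$. The vector field $y/|y|^2$ has divergence at least $(n-3)|y|^{-2}$, so integration by parts gives
$$\int\frac{u^2}{|y|^2}\,d\mu\le\frac4{(n-3)^2}\int|\nabla u|^2\,d\mu .$$
Hence $g_\eta$ satisfies $H(C\kappa,0)$ for every $\eta$.

On the axis, the Ricci curvature in the $z$-direction is $-(n-1)\kappa\eta^{-2}$. The unit ball at the origin contains $\{|y|<\frac12,\ |z|<\frac12\eta^{-\kappa}\}$. So its volume and its $L^{n/2}$ curvature both tend to infinity as $\eta\to0$. The quotients by $z\mapsto z+l$ satisfy the same Hardy inequality, and they collapse as $l\to0$. For small $\kappa$, Theorems A and B apply to all these metrics with the same constants.

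**Smallness of $\varepsilon$ is necessary.** The Eguchi–Hanson metric on $T^*S^2$ satisfies a Euclidean Sobolev inequality and has $\mathrm{Rm}\in L^2$. So it satisfies $H(\varepsilon,0)$ for some finite $\varepsilon$. But $T^*S^2$ is simply connected and not contractible, so it carries no complete flat metric.
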